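\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Av}{\mathop{\mathrm{Av}}\nolimits}
\renewcommand{\Re}{\mathop{\mathrm{Re}}}
\renewcommand{\Im}{\mathop{\mathrm{Im}}}

\begin{document}

\title{\textbf{Nested Optimal Thresholding and the Sharp Dini--Lipschitz Condition for Rearranged Fourier Series}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The partial sums of a trigonometric polynomial of degree $n$ can exceed its uniform norm by a factor of order $\log n$. Konyagin showed that reordering the terms brings this loss down to $\log\log n$. We prove that no ordering can do better in general. Consequently, every function with modulus of continuity $O(\omega(\delta))$ has a uniformly convergent rearrangement of its Fourier series if and only if $\omega(\delta)=o(1/\log\log(1/\delta))$. We treat an ordering as a nested family of $k$-thresholding indicators, so that the result gives the exact order of the gap between nested optimal $k$-thresholding and its convex relaxation. The proof constructs a polynomial whose bounded thresholdings all have a compressible structure, and then shows that the binary constraint costs a fixed amount at each of about $\log\log n$ scales.
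\end{abstract}

\section{Introduction}

Let $\T=\mathbb{R}/\Z$ and $e(x)=\exp(2\pi\mathrm{i}x)$, and let $T(x)=\sum_{j=1}^n c_je(jx)$ be a given polynomial. We want to order its terms so that all partial sums are uniformly small. The worst-case value of this problem is
\begin{equation}\label{Rn}
R(n)=\sup_{\|T\|_\infty\le1}\ \min_{\sigma}\ \max_{k\le n}\Big\|\sum_{j\le k}c_{\sigma(j)}e(\sigma(j)x)\Big\|_\infty ,
\end{equation}
where $\sigma$ ranges over the permutations of $\{1,\dots,n\}$. The growth of $R(n)$ decides how much smoothness guarantees a uniformly convergent rearrangement of a Fourier series. For the natural order, the corresponding quantity is of order $\log n$, and the smoothness needed is the Dini--Lipschitz condition $\omega(f,\delta)=o(1/\log(1/\delta))$ on the modulus of continuity \cite{Zyg}.

The subject goes back to Ul'yanov \cite{U64}, who asked whether continuity alone suffices. Earlier work falls into three groups. (i) R\'ev\'esz \cite{R90} proved that, for some rearrangement, a subsequence of the partial sums converges uniformly, and he reduced Ul'yanov's question to a uniform bound for polynomials. Further equivalent forms are given in \cite{HHP}, and noncommutative versions of the subsequence theorem in \cite{MV}. (ii) Ordering the terms by decreasing magnitude, that is, hard thresholding, can fail even almost everywhere \cite{Kor,N26}. Almost everywhere convergence of general rearranged orthogonal series is a separate problem, for which see \cite{L26}. (iii) Konyagin \cite{K03,K08} obtained quantitative results. In particular, he proved the following statement \cite{K08}.

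\vskip 0.06in
(K) \emph{If $f\in C(\T)$ and $\omega(f,\delta)=o(1/\log\log(1/\delta))$, then some rearrangement of the Fourier series of $f$ converges uniformly to $f$.}
\vskip 0.06in

\noindent Its finite counterpart is $R(n)=O(\log\log n)$. To our knowledge, it has remained open whether the double logarithm can be lowered.

We show that it cannot. There are absolute constants $c,C>0$ such that, for all large $n$,
\begin{equation}\label{main}
c\log\log n\le R(n)\le C\log\log n
\end{equation}
(Theorem \ref{ThmR}). Moreover, the condition in (K) is necessary as well as sufficient for every class defined by a modulus of continuity (Theorem \ref{ThmDL}). These statements include a negative answer to Ul'yanov's question. Our concern, however, is the exact rate, which requires every estimate on the main term to lose only a constant.

Our problem can be restated in terms of the optimal $k$-thresholding of Zhao \cite{Z20}. There the retained entries of a vector are encoded by an indicator $w\in\{0,1\}^n$ with $\sum w_j=k$. The indicator is chosen for its effect on a residual, and is then relaxed to $w\in[0,1]^n$. Problem (\ref{Rn}) asks for a nested family of such indicators, one for each $k$. Its relaxation has value one, attained by the constant vectors $w_j=k/n$. Thus $R(n)$ is an integrality gap. We use no theorem of \cite{Z20}, but parts of our proof resemble its two design principles: \emph{select entries by their effect on the residual, and apply hard thresholding only to compressible vectors.} A selection rule of the first kind shows that bounded polynomials with a sparse random spectrum have compressible coefficients (Lemma \ref{LemComp}). Hard thresholding then replaces an arbitrary bounded partial sum by an object with so few degrees of freedom that a random construction can defeat all such objects at once.

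Several ingredients have antecedents. Lemma \ref{LemComp} is a dual form of the quotient property, known for Gaussian and Bernoulli matrices \cite{W10,DPW}, and its test function is a stopped Riesz product \cite{Zyg}. Our building blocks are trigonometric versions of the address function of Boolean complexity. We also use the four-cycle method for quasirandomness \cite{CGW} and Rudin's moment bound for lacunary sums \cite{Ru}. The final summation over scales is a variant of Bochkarev's averaging method \cite{B80}.

Section 2 contains the auxiliary results and Section 3 the construction. The lower bound and its consequences are proved in Section 4.

\section{Preliminary}

\subsection{Notation}

The letters $c,C$ denote positive absolute constants, which may change from line to line. Norms and inner products on compact groups refer to the uniform probability measure. For an integer $m\ge1$ put
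$$K_m(x)=\frac1m\sum_{|t|<m}\Big(1-\frac{|t|}m\Big)e(tx).$$
Then $K_m\ge0$, $K_m(0)=1$ and $\sum_{r=0}^{m-1}K_m(x-r/m)=1$.

Throughout, $Q$ is a sufficiently large prime, and
$$d=\log Q,\quad \ell=\lfloor d^{1/10^6}\rfloor,\quad \gamma=\frac1{100\ell},\quad A=\frac{10}\gamma,\quad q=\lceil\log d\rceil .$$
Note that $Q^{\gamma/40}$ exceeds any fixed power of $d$, and that $(7\ell)^{2\sqrt d}\le Q^{\gamma/2}$. Let $\Lambda$ contain each element of $\{1,\dots,Q\}$ independently with probability $p=Q^{-\gamma}$, and put $N=|\Lambda|$. An event holds \emph{with high probability} if its probability tends to one as $Q\to\infty$.

The \emph{short span} of integers $g_1,\dots,g_r$ is the set of sums $\sum n_ig_i$ with integers $|n_i|\le3\ell$. The $g_i$ are \emph{unrelated} if only the trivial such sum is zero. A subset $Z$ of an abelian group is \emph{free} if $\sum_{z\in Z}n_zz\ne0$ whenever $0<\sum|n_z|\le2q$.

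\subsection{Characteristics of a random spectrum}

\begin{Lem}\label{LemSpan}
With high probability, the short span of any $r\le\sqrt d$ elements of $\{1,\dots,Q\}$ contains at most $Ar$ elements of $\Lambda$.
\end{Lem}

\emph{Proof.} For $r\ge1$ there are at most $Q^r$ such spans, each of size at most $Q^{\gamma/2}$. A given one contains $Ar$ elements of $\Lambda$ with probability at most $(pQ^{\gamma/2})^{Ar}=Q^{-5r}$. $\Box$

\begin{Lem}\label{LemComp}
With high probability the following holds. Let $f=\sum_{k\in\Lambda}c_ke(ky)$, and let $c_1^*\ge c_2^*\ge\cdots$ be the numbers $|c_k|$, followed by zeros. Then, for every integer $1\le D\le d$,
$$\sum_{i>AD}(c_i^*)^2\le CA^3D^{-1}\|f\|_\infty^2 .$$
\end{Lem}

\emph{Proof.} Put $B=Q^{\gamma/40}$ and $\theta=1/(128A)$. We build a nonnegative test function, one frequency at a time.

(I) \emph{The procedure.} The steps are $i=1,\dots,2^LD$, where $L$ is least with $2^LD\ge Q$. Stage $0$ consists of the steps $i\le D$, and stage $l\ge1$ of the steps $2^{l-1}D<i\le2^lD$. Step $i$ picks $\theta_i\in Q^{-2}\Z\cap[0,1]$, $k_i\in\{1,\dots,Q\}$ and $\zeta_i\in\{0,\pm1,\pm\mathrm{i}\}$. Starting from $\mu_0=1$, set
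$$x_i=\theta_i\Re(\zeta_ie(k_iy)),\quad \mu_i=\mu_{i-1}+x_i\rho_{i-1},\quad \rho_i=\mu_i1_{\{\mu_i\le B\}},\quad g_i=\rho_i-1 .$$
Then $\mu_i\ge0$ and $|g_i|\le B$. The \emph{residual} $E_i$ is the sum of $x_jg_{j-1}$ over the steps $j\le i$ in the stage of $i$. Let $S_i$ be the real function obtained by soft thresholding the Fourier coefficients of $E_i$ at level $2\theta\theta_i$. Thus $|\widehat S_i(a)|$ is the distance from $\widehat E_i(a)$ to the disc of that radius about zero. Put $E_0=S_0=0$.

Before step $i$, write $\rho,g,E,S$ for the functions with index $i-1$. Define $\delta_i=i^{-1/2}B^{-10}$, $\Theta(k)=\sum_a|\widehat E(a)|^2|\widehat g(a-k)|^2$, and
$$\omega_i(k)=\min\Big\{1,\ 1_{\{k_1,\dots,k_{i-1}\}}(k)+\delta_i^{-2}\Big(\frac{\Theta(k)}{\|E\|_2^2\|g\|_2^2}+\sum_\Psi\frac{|\widehat\Psi(k)|^2}{\|\Psi\|_2^2}\Big)\Big\},$$
where $\Psi$ runs over $\rho,\rho^2,gE,gS,E$, and $0/0=0$. Then $\sum_k\omega_i(k)\le7iB^{20}$. The function $\omega_i$ is determined by $D$ and the previous picks, for which there are at most $Q^{4i}$ possibilities. For each of them, Chernoff's inequality bounds the probability of $\sum_{k\in\Lambda}\omega_i(k)\ge Ai$ by $(21pB^{20}/A)^{Ai}\le Q^{-5i}$. So, with high probability,
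\begin{equation}\label{load}
\sum_{k\in\Lambda}\omega_i(k)<Ai\quad\textrm{for all $i$, all $D$ and all previous picks.}
\end{equation}

(II) \emph{The selection rule.} Assume (\ref{load}) and $\|f\|_\infty=1$. Let $\beta_l=2^{-l/2}\sum_{i\textrm{ in stage }l}c^*_{Ai}$. We may suppose that $\beta\ne0$. In stage $l$, let $\theta_i$ be $\theta2^{-l/2}\beta_l/\|\beta\|_2$ rounded down to a multiple of $Q^{-2}$, and denote this value by $\theta^{(l)}$. Among the $k\in\Lambda$ with $\omega_i(k)<1$, let $k_i$ maximize $|c_k|$, and choose $\zeta_i$ with $\Re(c_{k_i}\overline{\zeta_i})\ge|c_{k_i}|/2$. If there is no such $k$, take $\zeta_i=0$. In both cases (\ref{load}) gives
\begin{equation}\label{gain}
\Re\int fx_i\ge\theta_ic^*_{Ai}/4 .
\end{equation}
We also have
$$\sum\theta_i^2\le\theta^2d\le\tfrac12\log B,\qquad \sum\delta_i^2\le B^{-19},\qquad\sum\theta_i\delta_i\le B^{-9}.$$

(III) \emph{Control of the residual.} We show by induction that
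\begin{equation}\label{inv}
\int\mu_i\le1+B^{-8},\quad\int\mu_i^2\le2\sqrt B,\quad\|E_i\|_2\le B^2,\quad\|S_i\|_2\le B^{-2},\quad\sup|\widehat g_i|\le\theta .
\end{equation}
The selection rule gives $|\int x_i\Psi|\le\theta_i\delta_i\|\Psi\|_2$ for each of the five real functions $\Psi$. In what follows, $E$ and $S$ are read as zero at the first step of a stage. We obtain
\begin{eqnarray*}
\textstyle\int\mu_i&\le&\textstyle\int\mu_{i-1}+\theta_i\delta_iB,\\
\textstyle\int\mu_i^2&\le&\textstyle(1+\theta_i^2)\int\mu_{i-1}^2+2\theta_i\delta_iB^2,\\
\|E_i\|_2^2&\le&\|E\|_2^2+2\theta_i\delta_iB^3+\theta_i^2B^2 .
\end{eqnarray*}
Iterating these inequalities proves the first three bounds.

For the fourth we may assume that $x_i\ne0$. The Fourier coefficients of $x_ig$ have modulus at most $\theta\theta_i$. Hence $\widehat S_i(a)=\widehat S(a)=0$ if $|\widehat E(a)|\le\theta\theta_i$. For all other $a$ we use $|\widehat S_i(a)|\le|\widehat S(a)+\widehat{x_ig}(a)|$. As $\Theta$ is even, $\sum_a|\widehat E(a)|^2|\widehat{x_ig}(a)|^2\le\theta_i^2\Theta(k_i)$. Therefore
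$$\|S_i\|_2^2\le\|S\|_2^2+2\int x_igS+\theta^{-2}\Theta(k_i)\le\|S\|_2^2+2\theta_i\delta_i+\theta^{-2}B^6\delta_i^2,$$
and summation gives the fourth bound.

Finally, $g_i$ is the sum of $\sum_{j\le i}x_j$, one residual from each stage so far, and $\rho_i-\mu_i$. The nonzero $x_j$ have distinct frequencies, and $\|\rho_i-\mu_i\|_1\le B^{-1}\int\mu_i^2$. Thus
$$\sup|\widehat g_i|\le\theta/2+\sum_l(2\theta\theta^{(l)}+B^{-2})+2B^{-1/2}\le\theta .$$

(IV) \emph{Testing $f$.} Let $E^{(l)}$ be the residual at the end of stage $l$, and apply (\ref{load}) with $i=2^lD+1$. At most $2^{l+1}AD$ elements of $\Lambda$ have $\omega_i(k)=1$. On these, $|\widehat{E^{(l)}}|$ exceeds $2\theta\theta^{(l)}$ by a vector of $\ell_2$-norm at most $B^{-2}$. On the rest of $\Lambda$, the sum of $|\widehat{E^{(l)}}(k)|^2$ is at most $Ai\delta_i^2B^4=AB^{-16}$. Consequently
$$\Big|\int fE^{(l)}\Big|\le2\theta\theta^{(l)}\sum_{i\le2^{l+1}AD}c_i^*+2B^{-2}\le4A\theta\theta^{(l)}\Big(1+\sum_{l'\le l}2^{l'/2}\beta_{l'}\Big)+2B^{-2}.$$
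By the Cauchy--Schwarz and Young inequalities, the sum of these bounds over $l$ is at most $16A\theta^2(1+\|\beta\|_2)+o(1)$, and $16A\theta^2=\theta/8$. The final test function is $1+\sum x_i+\sum E^{(l)}$, and $\int f=0$. So (\ref{gain}) and (\ref{inv}) yield
$$1+o(1)\ge\theta\|\beta\|_2/4-\theta(1+\|\beta\|_2)/8,$$
whence $\|\beta\|_2\le CA$. Stage $l$ has at least $2^{l-1}D$ steps, so $c^*_{2^lAD}\le2^{1-l/2}\beta_l/D$. The sum of $(c_i^*)^2$ over $2^lAD<i\le2^{l+1}AD$ is therefore at most $4A\beta_l^2/D$. Summing over $l$ completes the proof. $\Box$

\vskip 0.07in

Next we show that progressions in $\Lambda$ sample it evenly. Put $\ell'=2\ell-1$ and $b_0=\lfloor Q/(8\ell)\rfloor$. Let $\mathcal B$ be the set of integers in $(b_0,2b_0]$ with no prime factor up to $2\ell$. By inclusion--exclusion and Mertens' theorem, $|\mathcal B|\ge cb_0/\log\ell$. A \emph{progression} will mean a set $I=\{a+tb:|t|<\ell\}\subseteq\Lambda$ with $b\in\mathcal B$. For $v:\Lambda\to[0,1]$, we write $v(I)$ for the mean of $v$ on $I$ and $\bar v$ for its mean on $\Lambda$.

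\begin{Lem}\label{LemProg}
With high probability, $pQ/2\le N\le2pQ$, there are at least $Q^{1.9}$ progressions, and a uniformly chosen progression $I$ satisfies, for every $v:\Lambda\to[0,1]$,
$$\mathbb E\,v(I)\le C\sqrt{\bar v},\qquad\mathbb E\,v(I)^2\le C\bar v^2+C\ell^{-1/5}.$$
\end{Lem}

\emph{Proof.} At least $Q|\mathcal B|/2$ pairs $(a,b)$ give a subset of $\{1,\dots,Q\}$, and at most $\ell'^2Q^3$ ordered pairs of these subsets intersect. Since $p^{\ell'}\ge Q^{-1/50}$, Chebyshev's inequality shows that with high probability there are at least $Q|\mathcal B|p^{\ell'}/4\ge Q^{1.9}$ progressions. It also gives the bounds on $N$.

On $\Z_Q$ define
$$\kappa(h)=\ell'^{-2}|\mathcal B|^{-1}\,\#\{(t,t',b):\ t\ne t',\ (t-t')b\equiv h\},$$
where $|t|,|t'|<\ell$ and $b\in\mathcal B$. The residue $h$ determines $t-t'$ and $b$, so $\kappa\le C(\log\ell)/Q$. Also $\sum\kappa\le1$. For $x\in Q^{-1}\Z/\Z$ we have
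$$\widehat\kappa(x):=\sum_h\kappa(h)e(hx)=\frac1{|\mathcal B|}\sum_{b\in\mathcal B}|\mathcal D(bx)|^2-\frac1{\ell'},\qquad\mathcal D(y)=\frac1{\ell'}\sum_{|t|<\ell}e(ty).$$
Here $|\mathcal D(y)|\le1/(2\ell'\|y\|)$, where $\|y\|$ is the distance from $y$ to $\Z$. Write $\kappa=\kappa_0+\kappa_1$, where $\kappa_0$ carries the frequencies with $\|x\|\le1/(4b_0)$. There are $O(\ell)$ of these, and for them $\|bx\|\ge b_0\|x\|$. So the sum of $|\widehat\kappa|$ over them is bounded, and $|\kappa_0|\le C/Q$.

For any other $x$, Dirichlet's theorem gives a reduced fraction $r/\nu$ with $2\le\nu\le4b_0$ and $|bx-br/\nu|\le1/(2\nu)$ for all $b\le2b_0$. Put $\delta=\ell^{-1/2}$. If $\nu\le1/(2\delta)$, then every $b\in\mathcal B$ is coprime to $\nu$, and $\|bx\|\ge\delta$. Otherwise $\|bx\|<\delta$ forces $\|br/\nu\|<2\delta$, which holds for at most $(b_0/\nu+1)(4\delta\nu+1)\le30\delta b_0$ values of $b$. Hence $|\widehat\kappa_1|\le C\ell^{-1/2}\log\ell$. By Parseval's identity,
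$$\sum_x\widehat\kappa_1(x)^4\le C\ell^{-1}\log^3\ell .$$

Let $\Gamma$ be the symmetric matrix, supported on $\Lambda\times\Lambda$, with entries
$$\Gamma(k,k')=\frac{p^{2-\ell'}}{\ell'^2|\mathcal B|}\,\#\{(a,b,t,t')\}-\kappa_0(k-k').$$
The count is over $a\in\Z_Q$, $b\in\mathcal B$ and $t\ne t'$ such that $a+tb\equiv k$, $a+t'b\equiv k'$, and all $\ell'$ terms lie in $\Lambda$ modulo $Q$.

Expand $\mathrm{tr}\,\Gamma^4$ over quadruples $(k_1,\dots,k_4)$. The corresponding product depends only on whether the corners $k_i$ and $O(\ell^3)$ points $(1-\lambda)k_i+\lambda k_{i+1}$, with $\lambda\ne0,1$, belong to $\Lambda$. Apart from $O(\ell^6Q^3)$ quadruples, distinct linear forms in this list take distinct values. For such a generic quadruple, given that the corners lie in $\Lambda$, the four entries are independent with means $\kappa_1(k_i-k_{i+1})$. All entries of $\Gamma$ and all values of $\kappa_1$ are $O(p^{-\ell'}(\log\ell)/Q)$, so the exceptional quadruples contribute $O(Q^{-1/2})$. Thus
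$$\mathbb E\,\mathrm{tr}\,\Gamma^4\le p^4\sum_x\widehat\kappa_1(x)^4+O(Q^{-1/2}),$$
and $\|\Gamma\|\le p\ell^{-1/5}$ with high probability.

Every progression is also a progression modulo $Q$. Dividing by the number of progressions, we get, for all $v,v':\Lambda\to[0,1]$,
$$\mathbb E\ \ell'^{-2}\sum_{t\ne t'}v(a+tb)v'(a+t'b)\le C\bar v\bar v'+C\ell^{-1/5}\sqrt{\bar v\bar v'} .$$
The choice $v'=1$ gives the first claim. The choice $v'=v$ gives the second, as the terms with $t=t'$ add at most $1/\ell'$. $\Box$

\subsection{Compressibility under real multipliers}

Let $P$ be a positive integer. We identify $\Z_{2P}$ with $\{-P,\dots,P-1\}$ and write $\chi_z(\xi)=e(-z\xi/(2P))$. The next lemma says that if a real multiple of a lacunary sum $U$ is compressible, then it is close to a combination of a few modulations of $U$. The number of modulations does not depend on the length of $U$.

\begin{Lem}\label{LemReal}
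Let $D\ge2$ be an integer and let $D^{17}\le s\le d^3$. Let $Z\subseteq\Z_{2P}$ be free with $|Z|\le s$, and let $U=\sum_{z\in Z}u_z\chi_z$ with $|u_z|\le1$. Let $w:\Z_{2P}\to[0,1]$. Suppose that the orthogonal projection $G$ of $Uw$ on some set $X$ of at most $Ds$ frequencies satisfies $\|Uw-G\|_2^2\le s/D$. Then there is a set $O\subseteq\Z_{2P}$ with $|O|\le4D^4$ such that
$$\mathrm{dist}\big(Uw,\ \mathrm{span}\{U\chi_m:m\in O\}\big)^2\le Cs\sqrt{q/D}.$$
\end{Lem}

\emph{Proof.} Put $\sigma=\|U\|_2$, which we may assume positive, and $E=Uw-G$. Then $\|G\|_2^2\le\sigma^2\le s$ and $\|E\|_\infty\le s^2$. Freeness gives $\|U\|_{2q}^{2q}\le q!\,\sigma^{2q}$. Since $\overline UUw$ is real, H\"older's inequality yields
\begin{equation}\label{imag}
\|\Im(\overline UG)\|_2^2\le\|UE\|_2^2\le\|U\|_{2q}^2\|E\|_\infty^{2/q}\|E\|_2^{2-2/q}\le Cqs^2/D .
\end{equation}
On the other hand,
\begin{equation}\label{forms}
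2\|\Im(\overline UG)\|_2^2=\sigma^2\|G\|_2^2+B_1(G,G)-\Re B_2(G,G),
\end{equation}
where $B_1(F,F')=\int(|U|^2-\sigma^2)F\overline{F'}$ and $B_2(F,F')=\int\overline U^2FF'$. Let $Y=Z\cup(-Z)$. The Fourier coefficients of $|U|^2-\sigma^2$ and $U^2$ are bounded by $2$ and supported on $Y+Y$. By freeness, a sum of at most four elements of $Y$ determines the corresponding formal integer combination of $Z$. In particular, distinct translates of $Y$ share at most two points.

Let $O$ consist of those $m$ with $|X\cap(m+Y)|\ge s/D^3$, together with their negatives. If there were $2D^4$ such translates, they would cover at least $2Ds-4D^8>|X|$ points of $X$. Hence $|O|\le4D^4$. Assign each point of $X\cap(O+Y)$ to one translate containing it. This gives an orthogonal decomposition
$$G=G_0+\sum_{m\in O}\chi_mV_m ,$$
where $V_m$ has spectrum in $Y$, and $G_0$ has spectrum in $X_0=X\setminus(O+Y)$. The set $X_0$ meets every translate of $Y$ in fewer than $s/D^3$ points. There are three kinds of terms in $B_1$ and $B_2$.

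(i) \emph{Terms involving $G_0$.} Let $x'\ne x''$, and suppose that $x=x'+y_1+y_2=x''+y_3+y_4$ with $y_i\in Y$. The formal sum $y_1+y_2-y_3-y_4$ is nonzero and is determined by $x''-x'$. So a fixed $y\in Y$ occurs among $y_1,y_2,-y_3,-y_4$ for all such $x$. This puts $x$ in one of two fixed translates of $Y$, and so there are at most $2s/D^3$ such $x$ in $X_0$. By the row-sum bound for its Gram matrix, the $0$--$1$ matrix of either relation $x\pm x'\in Y+Y$ on $X_0\times X$ has squared norm at most $|X|(1+2s/D^3)\le3s^2/D^2$. These terms therefore total $O(s^2/D)$.

(ii) \emph{Terms in $\chi_mV_m$ and $\chi_{m'}V_{m'}$, with $m\ne m'$ for $B_1$ and $m\ne-m'$ for $B_2$.} A nonzero group element has $O(s)$ representations as a sum of four elements of $Y$. The matrix of each such term thus has Frobenius norm $O(\sqrt s)$. These terms total $O(\sqrt s\,|O|\,\|G\|_2^2)=O(s^2/D)$.

(iii) \emph{The remaining terms.} Write $V_m=\sum_{z\in Z}(v_z\chi_z+v_z^-\chi_{-z})$, and let $v_z'$ be the coefficient of $\chi_z$ in $V_{-m}$. Direct expansion gives
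$$B_1(V_m,V_m)=\sum_{z\ne z'}u_z\overline{u_{z'}}\big(v_{z'}\overline{v_z}+v_z^-\overline{v_{z'}^-}\big)\ge|\langle V_m,U\rangle|^2-\|V_m\|_2^2,$$
$$B_2(V_m,V_{-m})=2\langle V_m,U\rangle\langle V_{-m},U\rangle-\sum_z\overline{u_z}^{\,2}v_zv_z' .$$

Put $\alpha_m=\langle V_m,U\rangle/\sigma^2$, so that $|\alpha_m|\le1$. Combining (\ref{imag}), (\ref{forms}) and (i)--(iii), we obtain
$$\sigma^2\Big(\|G_0\|_2^2+\sum_m\|V_m-\alpha_mU\|_2^2\Big)=\sigma^2\|G\|_2^2-\sum_m|\langle V_m,U\rangle|^2\le Cqs^2/D .$$
The translates $m+Y$ overlap in at most $|O|^2$ points. At each such point, at most one $V_m$ contributes, and the terms $\alpha_m\chi_mU$ contribute at most $|O|$ in total. So $\|G-\sum\alpha_m\chi_mU\|_2^2$ is at most twice the bracket on the left, plus $2|O|^4=O(s/D)$. The distance $\delta$ in the statement thus satisfies $\sigma^2\delta^2\le Cqs^2/D$. As $\delta\le\sigma$, the lemma follows. $\Box$

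\section{The extremal polynomial and its properties}

Fix a set $\Lambda$ satisfying Lemmas \ref{LemSpan}--\ref{LemProg}, and put $P=2\lceil d^2\rceil N$. The elements of $\Z_{2P}$ will be called \emph{addresses}. We construct a polynomial on $\T^2$ by placing bounded blocks at random addresses.

\vskip 0.08in
\textbf{Construction:} Perform S1 and S2 for $j=1,\dots,P/2$, and then perform S3.
\begin{itemize}
\item[S1.] Independently of the past, choose a uniform progression, with centre $a_{j,0}$ and difference $b_j$. Choose $\ell-1$ further progressions with difference $b_j$, uniformly and independently, with centres $a_{j,1},\dots,a_{j,\ell-1}$. Condition on the $\ell$ progressions being disjoint. Their union is \emph{block $j$}, and $b_j,a_{j,0},\dots,a_{j,\ell-1}$ are its \emph{generators}. Set
$$h_j(y)=\sum_{r=0}^{\ell-1}e(a_{j,r}y)K_\ell(b_jy-r/\ell).$$
\item[S2.] Independently of this block, choose $z_j$ uniformly among the unused even addresses.
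\item[S3.] Set $F(x,y)=\frac12\sum_jK_P\big(x-z_j/(2P)\big)h_j(y)$.
\end{itemize}

The properties of $K_m$ give $\|h_j\|_\infty\le1$ and $\|F\|_\infty\le1/2$. With $\Delta(\xi)=1-|\xi|/P$, we have
\begin{equation}\label{Fexp}
F(x,y)=\frac1{2P}\sum_{|\xi|<P}\ \sum_{k\in\Lambda}\Delta(\xi)U_k(\xi)e(\xi x+ky),\qquad U_k=\sum_j\widehat h_j(k)\chi_{z_j}.
\end{equation}
Let $Z_k$ be the set of addresses of the blocks containing $k$, and put $\sigma_k=\|U_k\|_2$. Since $|\widehat h_j(k)|\le1/\ell$, we have $\sigma_k^2\le|Z_k|/\ell^2$. The symbol $\Av$ denotes the average over the $P\ell/2$ chosen progressions, counted with multiplicity.

Deleting terms from (\ref{Fexp}) spreads each block over other addresses. The following definition describes where it goes.

\begin{Def}
Let $O=(O_k)_{k\in\Lambda}$ be a family of subsets of $\Z_{2P}$. Block $j$ \emph{reaches} the address $z$ under $O$ if $z-z_j\in O_k$ for some $k$ in block $j$. The address $z$ is \emph{clean} for $O$ if at most $\lceil d^{1/3}\rceil$ blocks reach it and their generators, taken together, are unrelated.
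\end{Def}

\begin{Lem}\label{LemCons}
With high probability the construction has the following properties.
\begin{itemize}
\item[\emph{(i)}] Every $v:\Lambda\to[0,1]$ satisfies $\Av v(I)\le C\sqrt{\bar v}+d^{-1/2}$ and $\Av v(I)^2\le C\bar v^2+C\ell^{-1/5}$.
\item[\emph{(ii)}] There are at most $N/d$ elements $k$ for which $|Z_k|\le d^3$ and $Z_k$ is not free.
\item[\emph{(iii)}] For every family $O$ with $\max|O_k|\le d^{1/40}$, all but $d^{-1/5}P$ addresses are clean.
\end{itemize}
\end{Lem}

\emph{Proof.} Consider S1 before the conditioning. The difference $b_j$ takes each value with probability at most $Q^{-0.9}$. Except with probability $Q^{-0.4}$, there are at least $Q^{1/2}$ progressions with this difference, and then the centres are independent with point probabilities at most $Q^{-1/2}$. Hence the conditioning changes the law by at most $Q^{-1/3}$ in total variation. These facts also give the following.

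\vskip 0.05in
($*$) For a fixed set of at most $(7\ell)^{\sqrt d}$ integers, the probability that it contains a nontrivial combination of the generators of block $j$, with coefficients bounded by $3\ell$, is at most $Q^{-1/4}$.
\vskip 0.05in

(i) Let $v,v'$ be indicator functions. By Hoeffding's inequality for the independent blocks, $\Av v(I)v'(I)$ is within $d^{-1/2}$ of the value $\mathbb E\,v(I)v'(I)$ for a uniform progression, except with probability $2\exp(-cP/d)$. There are $4^N$ pairs $(v,v')$, and $P\ge d^2N$, so with high probability this holds for all of them. By bilinearity it extends to all $[0,1]$-valued $v,v'$. Now apply Lemma \ref{LemProg}.

(ii) Condition on the blocks. If $|Z_k|\le d^3$, there are at most $(2d^3+1)^{2q}=Q^{o(1)}$ possible relations, and each holds with probability $O(q/P)$. Markov's inequality gives the claim.

(iii) Fix $O$ and put $L=\lceil d^{1/3}\rceil$. Each block reaches at most $2\ell^2d^{1/40}\le d^{1/30}$ addresses. Call block $j$ \emph{bad} if it reaches an address $z$ of one of two kinds:
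\begin{itemize}
\item[(a)] at least $L$ earlier blocks reach $z$;
\item[(b)] fewer than $L$ earlier blocks reach $z$, and the short span of their generators contains a combination as in ($*$).
\end{itemize}
An address reached by no bad block is clean.

Condition on the past. There are at most $d^{1/30}P/(2L)$ addresses of kind (a). By ($*$), the expected number of addresses of kind (b) is at most $2PQ^{-1/4}$. Given block $j$, the address $z_j$ is uniform over at least $P/2$ values. So block $j$ is bad with conditional probability at most
$$d^{1/30}\big(d^{1/30}/L+4Q^{-1/4}\big)\le d^{-1/4}.$$
By Azuma's inequality there are at most $d^{-1/4}P$ bad blocks, except with probability $\exp(-cd^{3/2}N)$. These blocks reach at most $d^{-1/5}P$ addresses. The number of families $O$ is at most $\exp(Cd^{41/40}N)$, so a union bound finishes the proof. $\Box$

\vskip 0.07in

Fix an outcome with these properties. From (i) and $\sigma_k^2\le|Z_k|/\ell^2$ we get
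\begin{equation}\label{mass}
\sum_{k\in\Lambda'}\sigma_k^2\le CP\big(\sqrt{|\Lambda'|/N}+d^{-1/2}\big)\quad\textrm{for every }\Lambda'\subseteq\Lambda .
\end{equation}

\section{Theoretical performance of rearrangements}

\subsection{Analysis of the extremal polynomial}

Fix any ordering of the pairs $(\xi,k)$ in (\ref{Fexp}). Let $M\ge1$ be a bound for the uniform norms of all its partial sums. Our aim is to prove $M\ge c\log\ell$, so we may assume that $M\le\log\ell$.

For a set $W$ of pairs, put $w_k^W(\xi)=\Delta(\xi)1_W(\xi,k)$. At the point $x=z/(2P)$, the sum of the terms of (\ref{Fexp}) indexed by $W$ equals
$$\sum_{k\in\Lambda}c_k^W(z)e(ky),\qquad c_k^W(z)=\langle U_kw_k^W,\chi_z\rangle .$$
Define the energy
$$\mathcal E(W)=\sum_{k,z}|c_k^W(z)|^2=\sum_k\|U_kw_k^W\|_2^2 .$$
It is additive in $W$. This is where the binary constraint enters, since additivity fails for relaxed indicators. As $F(z_j/(2P),\cdot)=h_j/2$ and $\|h_j\|_2^2\ge1/2$, the total energy $\mathcal E_*$ is at least $P/16$.

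Call $k$ \emph{regular} if $Z_k$ is free and $\sigma_k^2\ge d$. Consider the additive set function
$$\frac{\mathcal E(W)}{\mathcal E_*}+\frac1N\sum_{k\textrm{ regular}}\sigma_k^{-2}\langle|U_k|^2,w_k^W\rangle .$$
Put $J=\lfloor\ell^{1/10}\rfloor$. This function has total mass at most $2$, and by (\ref{mass}) its atoms are at most $1/J$. So there are initial segments $\emptyset=W_0\subseteq\dots\subseteq W_J$ of the ordering, the last containing all pairs, between which it increases by at most $3/J$. Write $w_k^i$ and $c_k^i$ for the objects attached to $W_i$. For regular $k$ put
$$v_i(k)=\sigma_k^{-2}\langle|U_k|^2,w_k^i-w_k^{i-1}\rangle,\qquad\alpha_k^i(m)=\sigma_k^{-2}\langle U_kw_k^i,U_k\chi_m\rangle ,$$
and let both be zero for the other $k$. Then
\begin{equation}\label{clock}
0\le v_i\le1,\qquad\bar v_i\le3/J,\qquad\mathcal E(W_i\setminus W_{i-1})\le3\mathcal E_*/J .
\end{equation}

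A family $O$ is \emph{admissible} if $\max|O_k|\le d^{1/40}$ and $O_k$ is empty unless $k$ is regular. For regular $k$, freeness shows that distinct unit vectors $U_k\chi_m/\sigma_k$ have inner products of modulus at most $1/d$. Their Gram matrix over $m\in O_k$ is therefore within $d^{-1/2}$ of the identity in operator norm. For $i<i'$, this and the definitions give
\begin{equation}\label{incr}
|\alpha_k^{i'}(m)-\alpha_k^i(m)|\le\sum_{i<l\le i'}v_l(k),\qquad\sum_{m\in O_k}|\alpha_k^{i'}(m)-\alpha_k^i(m)|^2\le2\sum_{i<l\le i'}v_l(k).
\end{equation}
We approximate $U_kw_k^i$ by $U_k\sum_{m\in O_k}\alpha_k^i(m)\chi_m$, whose Fourier coefficients are
$$c_k^i(z;O)=\sum_j\widehat h_j(k)\,\alpha_k^i(z-z_j)\,1_{O_k}(z-z_j).$$

\begin{Lem}\label{LemApprox}
Let $H=\ell^{10}$ or $H=\ell^{500}$. There is an admissible family with sets of size at most $H^{49}$ such that every admissible family $O$ containing it satisfies
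$$\sum_{k,z}|c_k^i(z)-c_k^i(z;O)|^2\le P/H,\qquad i=0,\dots,J .$$
\end{Lem}

\emph{Proof.} Fix $i$, and put $D=H^{12}$ and $s=H^4P/N$. Then $D\le d$ and $D^{17}\le s\le d^3$. At each address $z$, apply hard thresholding to $(c_k^i(z))_{k\in\Lambda}$, retaining $AD$ entries. Let $X_k$ be the set of addresses at which $k$ is retained, and put $\varepsilon_k=\sum_{z\notin X_k}|c_k^i(z)|^2$. By counting and by Lemma \ref{LemComp},
$$\sum_k|Z_k|\le P\ell^2,\qquad\sum_k|X_k|\le2PAD,\qquad\sum_k\varepsilon_k\le CPA^3M^2/D .$$
Let $\Lambda'$ be the set of $k$ for which at least one of the following fails:
$$|Z_k|\le s,\qquad|X_k|\le Ds,\qquad\varepsilon_k\le s/D,\qquad Z_k\textrm{ is free}.$$
By Markov's inequality and Lemma \ref{LemCons}(ii), $|\Lambda'|\le H^{-3}N$. For each regular $k\notin\Lambda'$, Lemma \ref{LemReal} supplies a set of size at most $4H^{48}$. For the other $k$ take the empty set. The unions of these sets over $i$ form the required family.

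Let $O$ contain this family, and let $\delta_k$ be the distance from $U_kw_k^i$ to the span of the $U_k\chi_m$, $m\in O_k$. We always have $\delta_k\le\sigma_k$. Treating separately the elements of $\Lambda'$ (by (\ref{mass})), the remaining $k$ with $\sigma_k^2<d$, and all the rest, we find
$$\sum_k\delta_k^2\le CPH^{-3/2}+Nd+CNs\sqrt{q/D}=o(P/H).$$
By the bound on the Gram matrix, the approximation error for $k$ is at most $\delta_k+d^{-1/2}\sigma_k$. Since $\sum\sigma_k^2\le P$, the lemma follows. $\Box$

\vskip 0.07in

Let $O^0$ be the family obtained for $H=\ell^{10}$, and let $O$ be its union with the family obtained for $H=\ell^{500}$. Then $O$ is admissible, because $\ell^{25000}\le d^{1/40}$. From now on, ``clean'' means clean for $O$. Let $\mathcal M_j$ be the set of $m$ such that $z_j+m$ is clean and is reached by block $j$ under $O^0$. For a progression $I=\{a+tb\}$ of block $j$, define a function on $\mathcal M_j\times\T$ by
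$$\Phi_I^i(m,y)=\frac1\ell\sum_{|t|<\ell}\Big(1-\frac{|t|}\ell\Big)\Big(1-\frac{|t|}{2\ell}\Big)\alpha^i_{a+tb}(m)\,1_{O_{a+tb}}(m)\,e(ty).$$
The norms of these functions are taken with respect to $\ell$ times the product of counting measure and Lebesgue measure. The next two lemmas show that they are small in $L^1$, but move quickly in $L^2$.

\begin{Lem}\label{LemL1}
For every $i$, $\Av\|\Phi_I^i\|_1\le CM$.
\end{Lem}

\emph{Proof.} Let $z$ be clean, and let $\mathcal A_z$ be the set of blocks reaching $z$ under $O^0$. For $\varphi_j,\psi_{j,r}\in\T$ put
$$\mu(y)=\prod_{j\in\mathcal A_z}\Big[2\ell K_{2\ell}(b_jy-\varphi_j)\prod_{r=0}^{\ell-1}\big(1+\cos2\pi(a_{j,r}y-\psi_{j,r})\big)\Big]\ge0 .$$
The generators of all blocks reaching $z$ under $O$ are unrelated. Hence $\int\mu=1$, and for $j\in\mathcal A_z$ and $|t|<\ell$,
$$\int e((a_{j,r}+tb_j)y)\mu(y)\,dy=\frac12\Big(1-\frac{|t|}{2\ell}\Big)e(\psi_{j,r}+t\varphi_j).$$
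The same integral vanishes for the other blocks reaching $z$ under $O$. Therefore
$$\int\sum_kc_k^i(z;O)e(ky)\,\mu(y)\,dy=\frac12\sum_{j\in\mathcal A_z}\sum_re(\psi_{j,r})\,\Phi^i_{I_{j,r}}(z-z_j,\varphi_j-r/\ell),$$
where $I_{j,r}$ is the $r$th progression of block $j$.

With $c_k^i(z)$ in place of $c_k^i(z;O)$, the left side has modulus at most $M$. By Lemma \ref{LemSpan}, $\widehat\mu$ is nonzero on at most $A(\ell+1)|\mathcal A_z|$ elements of $\Lambda$, and $|\widehat\mu|\le1$. Choose the $\psi_{j,r}$ so that every term on the right is nonnegative, and then average over the $\varphi_j$. This gives
$$\frac12\sum_{j\in\mathcal A_z}\sum_r\int|\Phi^i_{I_{j,r}}(z-z_j,y)|\,dy\le M+\Big(A(\ell+1)|\mathcal A_z|\sum_k|c_k^i(z)-c_k^i(z;O)|^2\Big)^{1/2}.$$
Now sum over the clean $z$. Since $\sum_z|\mathcal A_z|\le P\ell^{492}$, the Cauchy--Schwarz inequality and Lemma \ref{LemApprox} with $H=\ell^{500}$ give $\frac P4\Av\|\Phi_I^i\|_1\le2PM+P$. $\Box$

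\begin{Lem}\label{LemL2}
For every integer $1\le h\le\sqrt J$,
$$\Av\sum_{i=0}^{J-h}\|\Phi_I^{i+h}-\Phi_I^i\|_2^2\ge h/200 .$$
\end{Lem}

\emph{Proof.} The blocks reaching a clean address are disjoint, and $1-|t|/(2\ell)\ge1/2$. By Parseval's identity,
$$2P\Av\|\Phi_I^{i+h}-\Phi_I^i\|_2^2\ge\sum_{z\textrm{ clean}}\ \sum_k|c_k^{i+h}(z;O^0)-c_k^i(z;O^0)|^2 .$$
Each address contributes at most $4M^2$ to $\mathcal E(W_{i+h}\setminus W_i)$. By Lemma \ref{LemCons}(iii) and Lemma \ref{LemApprox} with $H=\ell^{10}$, the right side is at least
$$\tfrac12\mathcal E(W_{i+h}\setminus W_i)-2M^2d^{-1/5}P-4\ell^{-10}P\ \ge\ \tfrac12\mathcal E(W_{i+h}\setminus W_i)-P/\ell .$$
By additivity and (\ref{clock}),
$$\sum_i\mathcal E(W_{i+h}\setminus W_i)\ge h(1-6h/J)\mathcal E_*\ge hP/32 .$$
So the sum in the lemma is at least $h/128-J/\ell\ge h/200$. $\Box$

\vskip 0.07in

We can now prove the main estimate.

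\begin{Thm}\label{ThmF}
Every ordering of the terms of $F$ has a partial sum of uniform norm at least $c\log\log Q$.
\end{Thm}

\emph{Proof.} For a progression $I$ and $0\le i\le J$, let $\tau_i(I)$ be the largest mean of the numbers $2v_l(I)$ over an interval of indices that ends at $i$ or begins at $i+1$. By (\ref{incr}), for every $i'$,
\begin{equation}\label{speed}
\|\Phi_I^{i'}-\Phi_I^i\|_\infty\le|i'-i|\,\tau_i(I),\qquad\|\Phi_I^{i'}-\Phi_I^i\|_2^2\le2|i'-i|\,\tau_i(I).
\end{equation}
The Hardy--Littlewood maximal inequality, Lemma \ref{LemCons}(i) and (\ref{clock}) give
$$\Av\sum_i\tau_i(I)^2\le C\Av\sum_lv_l(I)^2\le CJ(J^{-2}+\ell^{-1/5})\le C/J .$$

Call $i$ \emph{slow} for $I$ if $\tau_i(I)\le\lambda/J$. By (\ref{speed}), the pairs $(i,i+h)$ with an endpoint that is not slow contribute at most
$$4h\,\frac J\lambda\Av\sum_i\tau_i(I)^2\le\frac{Ch}\lambda$$
to the sum in Lemma \ref{LemL2}. Fix an absolute constant $\lambda$ for which this is at most $h/400$. Dividing by $h^2$ and summing over $h\le\sqrt J$, we obtain
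\begin{equation}\label{lower}
\Av\sum_{i<i'\textrm{ slow}}\frac{\|\Phi_I^{i'}-\Phi_I^i\|_2^2}{(i'-i)^2}\ge\frac{\log J}{800}.
\end{equation}

We bound the same quantity from above, pointwise in $(m,y)$. Charge each slow pair to the endpoint at which $|\Phi_I|$ is larger. If this endpoint is $i$ and the other is at distance $h$, then the difference has modulus at most $\min\{\lambda h/J,\,2|\Phi_I^i|\}$. For $\alpha,\beta\ge0$ one has
$$\sum_{h\ge1}h^{-2}\min\{\alpha h,\beta\}^2\le3\alpha\beta .$$
So the total charged to $i$ is at most $12\lambda|\Phi_I^i|/J$. After integration, Lemma \ref{LemL1} bounds the left side of (\ref{lower}) by $CM$. Hence $M\ge c\log J\ge c\log\log Q$. $\Box$

\subsection{Analysis of polynomials and series on the circle}

A rearrangement of a Fourier series may permute either the exponentials or the real terms $a_k\cos2\pi kx+b_k\sin2\pi kx$. The following standard gluing argument covers both conventions.

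\begin{Lem}\label{LemGlue}
Let $n_{j+1}\ge4n_j$, and let $\varepsilon_j>0$ satisfy $\sum\varepsilon_j<\infty$ and $\inf_j\varepsilon_jR(n_j)>0$. Then there is a real $f\in C(\T)$ with
$$\omega(f,\delta)\le C\sum_j\varepsilon_j\min\{1,n_j\delta\}$$
whose Fourier series has no uniformly convergent rearrangement.
\end{Lem}

\emph{Proof.} Take $T_j$ with spectrum in $(n_j,2n_j]$ and $\|T_j\|_\infty\le1$, such that each of its orderings has a partial sum of norm at least $R(n_j)/2$. Put $f=\Re\sum\varepsilon_jT_j$. Bernstein's inequality gives the bound on $\omega(f,\delta)$.

Let $\Pi_j$ be the trapezoidal Fourier multiplier that equals one on $[n_j,2n_j]$ and vanishes outside $(n_j/2,5n_j/2)$. These operators are uniformly bounded on $C(\T)$. Suppose that the partial sums $S_m$ of a rearrangement converge uniformly. Given $\eta>0$, choose $m_0$ with $\|S_m-S_{m_0}\|_\infty\le\eta$ for $m\ge m_0$. For large $j$ we have $\Pi_jS_{m_0}=0$, and $\Pi_j(S_m-S_{m_0})$ runs through the partial sums of an ordering of $\varepsilon_jT_j/2$. Thus $\varepsilon_jR(n_j)\le C\eta$, which is impossible for small $\eta$. $\Box$

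\begin{Thm}\label{ThmR}
The bounds (\ref{main}) hold for all sufficiently large $n$.
\end{Thm}

\emph{Proof.} Choose a prime $Q\in[n^{1/3}/2,n^{1/3}]$, and put $T(y)=F(13Qy,y)$. The frequencies $13Q\xi+k$ are distinct and lie in an interval of length at most $26QP\le n$. After a modulation they lie in $\{1,\dots,n\}$, and an ordering of this set induces an ordering of the terms of $F$.

Let $G$ be any sum of terms of $F$, and let $|G|$ attain its maximum at $(x,y)$. There is $y'$ with $13Qy'\equiv x$ and $|y'-y|\le1/(13Q)$. Since $G$ has degree at most $Q$ in its second variable, Bernstein's inequality gives
$$|G(13Qy',y')|\ge(1-2\pi/13)\|G\|_\infty\ge\|G\|_\infty/2 .$$
The lower bound now follows from Theorem \ref{ThmF}.

The upper bound is Konyagin's. For completeness we derive it from (K). If it failed, we could choose $n_j$ with $\log\log n_{j+1}\ge2\log\log n_j$ and $\varepsilon_j:=1/R(n_j)=o(1/\log\log n_j)$. Splitting the sum in Lemma \ref{LemGlue} at $n_j=\delta^{-1/2}$ would give $\omega(f,\delta)=o(1/\log\log(1/\delta))$, contrary to (K). $\Box$

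\begin{Thm}\label{ThmDL}
Let $\omega$ be continuous, nondecreasing and subadditive, with $\omega(0)=0$. Then the following statements are equivalent:
\begin{itemize}
\item[\emph{(a)}] The Fourier series of every $f\in C(\T)$ with $\omega(f,\delta)=O(\omega(\delta))$ has a uniformly convergent rearrangement.
\item[\emph{(b)}] $\omega(\delta)\log\log(1/\delta)\to0$ as $\delta\to0$.
\end{itemize}
\end{Thm}

\emph{Proof.} That (b) implies (a) is (K). Suppose that (b) fails. Then there are $c_0>0$ and integers $n_j\to\infty$ with $\omega(1/n_j)\ge c_0\varepsilon_j$, where $\varepsilon_j=1/\log\log n_j$. Pass to a subsequence with $\varepsilon_{j+1}\le\varepsilon_j/2$ and $\varepsilon_{j+1}n_{j+1}\ge2\varepsilon_jn_j$. By Theorem \ref{ThmR}, Lemma \ref{LemGlue} applies. For $1/n_{j+1}\le\delta\le1/n_j$, the resulting function satisfies
$$\omega(f,\delta)\le C(\varepsilon_jn_j\delta+\varepsilon_{j+1})\le\frac C{c_0}\big(n_j\delta\,\omega(1/n_j)+\omega(1/n_{j+1})\big)\le\frac{3C}{c_0}\,\omega(\delta),$$
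by subadditivity and monotonicity. So (a) fails. $\Box$

\section{Conclusions and future work}

Choosing the best order for the terms of a Fourier series replaces the logarithm of the Dini--Lipschitz theory by exactly a double logarithm. In the language of thresholding, nested binary indicators lose a factor of order $\log\log n$ against their convex relaxation in the uniform norm.

Several questions remain. Our constant $c$ is very small, and the argument applies only for very large $n$. The extremal polynomial is random, and an explicit example would be of interest. Finally, the proof uses the nesting of the indicators. If only a single set of $k$ terms is to be selected, Konyagin \cite{K03} achieves the smaller factor $O(\log\log\log n)$, and we have not determined whether that bound is sharp.

\end{document}
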